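# The phase transition of canonical correlation analysis without independence structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bao, Hu, Pan and Zhou found the phase transition for the largest sample canonical correlations of two high-dimensional Gaussian vectors. We prove that it holds, with the same threshold and the same limits, for every joint distribution whose two whitened marginals have concentrated length and nearly orthogonal independent copies. The dependence between the two vectors may be arbitrary and nonlinear, and quadratic forms need not concentrate. The orthogonality scale is optimal up to a power of the logarithm. The same argument gives the Bai–Yin law under these hypotheses, which settles a conjecture of Ambainis, Harrow and Hastings. It also gives both spectral edges for random subsets of incoherent tight frames, which answers questions of Farrell, Magsino–Mixon–Parshall and Kunisky.

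## 1. Introduction

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. For matrices, $O(\cdot)$ and $o(\cdot)$ refer to $\|\cdot\|$. "Whp" means with probability tending to one, and all limits of random quantities are in probability.

### 1.1 Setting and previous results

Let $(x_i,y_i)_{i\le n}$ be independent copies of $(x,y)\in\mathbb R^p\times\mathbb R^q$, where
$$q\le p,\qquad p/n\to c_1,\qquad q/n\to c_2>0,\qquad c_1+c_2<1. \tag{1}$$
Put $S_{xy}=n^{-1}\sum x_iy_i^*$, and define $S_{xx},S_{yy},S_{yx}$ likewise. The squared sample canonical correlations $\lambda_1\ge\dots\ge\lambda_q$ are the top $q$ eigenvalues of $S_{xx}^{-1}S_{xy}S_{yy}^{-1}S_{yx}$. They are invariant under invertible linear maps of $x$ and of $y$. We therefore take both vectors *isotropic*: $\mathbb Exx^*=I$ and $\mathbb Eyy^*=I$. Define
$$d_\pm=d_\pm(c_1,c_2)=\Big(\sqrt{c_1(1-c_2)}\pm\sqrt{c_2(1-c_1)}\Big)^2,\qquad r_c=\sqrt{\frac{c_1c_2}{(1-c_1)(1-c_2)}},$$
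$$\gamma(r)=r\,(1-c_1+c_1/r)(1-c_2+c_2/r).$$

For independent Gaussian vectors, Wachter [22] showed that the empirical law of the $\lambda_j$ has the limiting density $\sqrt{(d_+-t)(t-d_-)}/(2\pi c_2t(1-t))$ on $[d_-,d_+]$. For jointly Gaussian vectors with finite-rank cross-covariance, Bao, Hu, Pan and Zhou [2] showed that a squared population correlation $r$ produces an outlier at $\gamma(r)$ exactly when $r>r_c$.

Ma and Yang [14] extended this to the factor model $x=C_1\xi+Az$, $y=C_2\xi'+Bz$, in which all coordinates of $\xi,\xi',z$ are independent. Bykhovskaya and Gorin [5] determined the behaviour of the canonical variables in the Gaussian model and in several signal-plus-noise extensions. In these results the two vectors are independent once a finite-dimensional signal is removed.

Dependent coordinates are better understood for a single covariance matrix. Chafaï and Tikhomirov [6] obtained the Bai–Yin edges from tail bounds on all projections of $x$. Fan, Ma, Paquette and Wang [8], Ma and Misiakiewicz [13], and Chen and Lyu [7] obtained local laws and the Tracy–Widom law from concentration of all quadratic forms $x^*Ax$. Hypotheses of this kind allow the resolvent to be treated as an arbitrary matrix independent of $x$. We do not use one.

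### 1.2 New results

**Definition.** An isotropic real or complex vector $x$ of dimension $p\to\infty$ is *incoherent* if, with $x'$ an independent copy,

- **(I1)** $\mathbb E\big[(p+|x|^2)\,\mathbf 1\{\,||x|^2-p|>\eta p\}\big]\to0$ for every $\eta>0$;
- **(I2)** $\mathbb P\big(|\langle x,x'\rangle|>Cp/\log^7p\big)\le Cp^{-2}\log^{-12}p$ for some constant $C$.

Informally, the Gram matrix of the sample, divided by $p$, is entrywise close to the identity. Isotropy gives $\mathbb E|\langle x,x'\rangle|^2=p$, so (I2) only concerns values far above the typical size $\sqrt p$.

Write the singular value decomposition of the cross-covariance as $\mathbb Exy^*=\sum_i (r_i^{(n)})^{1/2}u_iv_i^*$, in decreasing order. Let $\hat u_j$ be the eigenvectors of $S_{xx}^{-1}S_{xy}S_{yy}^{-1}S_{yx}$, normalized by $\hat u_j^*S_{xx}\hat u_l=\delta_{jl}$.

**Theorem 1.** Assume (1). Let $x$ and $y$ each be incoherent, with any joint law. Suppose that, for a fixed $k\ge0$, we have $r_i^{(n)}\to r_i\in(0,1]$ for $i\le k$ and $r_{k+1}^{(n)}\to0$. Put $r_i=0$ for $i>k$.

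**(a)** The empirical law of $\lambda_1,\dots,\lambda_q$ converges to Wachter's law, and $\lambda_q\to d_-$.

**(b)** For each fixed $i$, $\lambda_i\to\gamma(r_i)$ if $r_i>r_c$, and $\lambda_i\to d_+$ otherwise.

**(c)** Let $i\le k$. If $r_i\le r_c$, then $\langle\hat u_i,u_i\rangle\to0$. If $r_i>r_c$ and $r_i\neq r_j$ for all $j\ne i$, then
$$\langle\hat u_i,u_i\rangle^2\to\frac{r_i^2-r_c^2}{(r_i-r_c^2)\big((1-c_1)r_i+c_1\big)}.$$

If $\mathbb Ex=0$ and $\mathbb Ey=0$, then (a) and (b) also hold for empirically centered data.

The joint law enters only through $\mathbb Exy^*$. For example, let $x$ be uniform on $\{\pm1\}^p$ and let $y=(x_1x_2,\dots,x_qx_{q+1})$, with $q<p$. Although $y$ is a function of $x$, the limits are those for independent Gaussian vectors.

**Theorem 2.** Let $x$ be incoherent and let $p/n\to c\in(0,\infty)$. Then the spectral law of $S_{xx}$ converges to the Marchenko–Pastur law. Its largest eigenvalue tends to $(1+\sqrt c)^2$, and its $\min(p,n)$-th largest eigenvalue tends to $(1-\sqrt c)^2$.

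Section 7 verifies incoherence for i.i.d. coordinates with four moments, for the isotropic vectors of [8, 13], and for random product states of any local dimension. For product states with a fixed number of factors, Ambainis, Harrow and Hastings [1] proved the upper edge and conjectured the lower edge. Theorem 2 proves their conjecture. It also covers products of qubits, for which quadratic forms do not concentrate.

Section 7 also shows that Theorem 1 is false if $\log^7p$ in (I2) is replaced by $\log p$.

**Theorem 3.** Fix $\alpha,\beta\in(0,1)$. Let $P$ be a deterministic real or complex $N\times N$ orthogonal projection with
$$\max_i|P_{ii}-\alpha|\to0,\qquad \max_{i\ne j}|P_{ij}|=o(\log^{-3}N).$$
Let $S\subset[N]$ be a uniformly random subset of a given size, with $|S|/N\to\beta$. Then the largest eigenvalue of the submatrix $P_{S,S}$ tends to $d_+(\alpha,\beta)$ if $\alpha+\beta\le1$, and to $1$ otherwise. Its $\min(\operatorname{rank}P,|S|)$-th largest eigenvalue tends to $d_-(\alpha,\beta)$.

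This covers all equiangular tight frames of aspect ratio tending to $\alpha$, including Paley frames, as well as Fourier frames with random frequencies. Haikin, Zamir and Gavish [10] conjectured that random subframes follow Wachter's law. Convergence of the spectral law is due to Farrell [9] and Magsino, Mixon and Parshall [15] in special cases, and to Kunisky [11] for coherence $N^{-1/2+o(1)}$. The extreme eigenvalues were left open; see [11, open problems 2 and 5].

Our theorems concern first-order limits. We do not obtain the fluctuation results that are known in the narrower models.

### 1.3 Method

We add the observations one at a time, centered so that the resolvent is nearly a martingale. We show that the observations not yet added remain incoherent *with respect to the current resolvent*. This replaces concentration of quadratic forms.

Several ingredients have precedents:

- Low-rank updates with a moving barrier appear in [3, 20, 6].
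- Resolvent martingales appear in [18].
- Random-order elimination analysed by matrix martingales appears in [12].
- The centering (H3) below is Soven's coherent potential condition [19].
- The monotonicity (H4) is a form of the Silverstein–Choi criterion [17].

The new step is the closed system of estimates (G1)–(G3).

## 2. Incoherence persists under random updates

Fix $\kappa\ge2$. Let $m\le\kappa N$, $N'\le(1-1/\kappa)N$, $\rho\in(0,1]$ and $\ell=\log N$. Consider the following data:

- deterministic matrices $W_0,W_1,\dots,W_N$, each with $m$ rows and at most $\kappa$ columns;
- deterministic invertible Hermitian $m\times m$ matrices $M(\theta)$, for $\theta\in[-1,1]$;
- independent random functions $\Gamma_1(\theta),\dots,\Gamma_N(\theta)$ with Hermitian matrix values;
- an independent uniform permutation $\pi$ of $[N]$.

The matrix $W_0$ only holds test vectors. For $t\le N'$ put
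$$H_t(\theta)=M(\theta)^{-1}-\sum_{s\le t}W_{\pi(s)}\Gamma_{\pi(s)}(\theta)W_{\pi(s)}^*,\qquad g_i=W_i^*MW_i.$$

**Theorem 4.** Suppose that the following hold for all $\theta$.

- **(H1)** $|W_i|\le\kappa$, $\|M\|\le\kappa$, and $\rho\sum_{i\ge1}W_iW_i^*\preceq\kappa I$.
- **(H2)** $|W_i^*MW_j|\le\ell^{-3}$ for $0\le i<j\le N$.
- **(H3)** $T_i:=\Gamma_i(I-g_i\Gamma_i)^{-1}$ exists, with $\|T_i\|\le\kappa$, $\mathbb ET_i=0$ and $\mathbb E\|T_i\|^2\le\kappa\rho$.
- **(H4)** Almost surely each $H_t$ is $C^1$ in $\theta$, and $\kappa^{-1}I\preceq\partial_\theta H_t\preceq\kappa I$.

Put $H=H_{N'}(0)$. For $N\ge N_0(\kappa)$, with probability at least $1-N^{-10}$, the following hold at $\theta=0$. The sums run over $i\in\{\pi(1),\dots,\pi(N')\}$.

1. $\|H^{-1}\|\le2\kappa$.
2. $|W_0^*(H^{-1}-M)W_0|\le\ell^{-2}$.
3. $\big|\log|\det(MH)|-\sum\log|\det(I-g_i\Gamma_i)|\big|\le\ell^{-2}\sum\|T_i\|$.
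4. If $W_1,\dots,W_N$ are single columns, then $\operatorname{neg}H=\operatorname{neg}M+\sum\operatorname{sgn}(\Gamma_i)\mathbf 1\{g_i\Gamma_i>1\}$, where $\operatorname{neg}$ counts negative eigenvalues.

**Proof.** Set
$$\epsilon=\ell^{-3},\quad\Lambda=\ell^{-2.4},\quad L=\ell^{1.2},\quad J=\lceil\ell^{1.1}\rceil,\quad h=\frac1{2J^2},\quad\omega=\ell^{1.05}.$$
These choices ensure that
$$\frac\Lambda h,\quad hL,\quad\frac JL,\quad\frac\omega J,\quad\frac{\epsilon\sqrt\omega}\Lambda,\quad\frac{L\Lambda^2}\epsilon,\quad L\Lambda\omega\quad\text{all tend to }0. \tag{2}$$
Let $\Lambda_t=\Lambda e^{At/N}$ and $\phi_t=A\epsilon^2e^{At/N}$, where $A=A(\kappa)$ is a large constant. In this proof, constants $C$ depend on $\kappa$ but **not** on $A$. The notations $O(\cdot)$ and $o(\cdot)$ may depend on both.

We use the following consequence of the matrix Freedman inequality [21]. Let $X_s$ be Hermitian of size at most $\kappa N$ and measurable at time $s+1$, and let $\mathbb E_s$ denote conditional expectation at time $s$. If $\|X_s\|\le b$ and $\sum_s\|\mathbb E_sX_s^2\|\le v$, then with probability at least $1-2\kappa Ne^{-\omega}$,
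$$\max_t\Big\|\sum_{s<t}(X_s-\mathbb E_sX_s)\Big\|\le C(\sqrt{v\omega}+b\omega). \tag{3}$$
For blocks of bounded size, we apply (3) to the real and imaginary parts of each entry.

**Good times.** Let $U_t=[N]\setminus\{\pi(1),\dots,\pi(t)\}$ and $U_t^+=U_t\cup\{0\}$. Define
$$G_t=H_t^{-1},\qquad K_{ij}=W_i^*G_tW_j,\qquad F_t(i)=\rho\sum_{j\in U_t\setminus\{i\}}|K_{ij}|^4.$$
Time $t$ belongs to the epoch $e(t)=\lceil Jt/N\rceil$. Epoch $e$ uses the grid
$$\Theta_e=h\mathbb Z\cap\Big[-1+\frac e{2J},\,1-\frac e{2J}\Big].$$
Call $t$ *good* if, for all $\theta\in\Theta_{e(t)}$ and all $i,j\in U_t^+$,

- **(G1)** $H_t$ is invertible and $\|G_t\|\le L$;
- **(G2)** $|K_{ij}-W_i^*MW_j|\le\Lambda_t$;
- **(G3)** $F_t(i)\le\phi_t$.

By (H1) and (H2), $F_0(i)\le C\epsilon^2$. So time $0$ is good when $A$ is large.

**Step 1: deterministic consequences.** Let $t$ be good. Since $\kappa hL<1$, the matrix $H_t$ is invertible on the whole interval spanned by $\Theta_{e(t)}$. By (H4), each ordered eigenvalue increases at rate at least $1/\kappa$, and none vanishes on that interval. Hence
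$$\|G_t(\theta)\|\le\kappa/\delta\quad\text{whenever $[\theta-\delta,\theta+\delta]$ lies in that interval.} \tag{4}$$

Next let $\theta,\theta'$ be adjacent grid points. Write $G=G_t(\theta)$, $G'=G_t(\theta')$ and $D=H_t(\theta')-H_t(\theta)$. Then
$$G-G'=GDG-GDG'DG.$$
The matrix $D$ is definite, with eigenvalues of modulus between $h/\kappa$ and $\kappa h$. Also $\|M(\theta)-M(\theta')\|\le\kappa^3h$, by (H4) at $t=0$. For a column $w$ of $W_i$ with $i\in U_t^+$, condition (G2) therefore gives
$$(h/\kappa-\kappa^2h^2L)\,|Gw|^2\le|w^*(G-G')w|\le2\Lambda_t+Ch.$$
Using (2), (H1) and (H2), we obtain for all distinct $i,j\in U_t^+$
$$|G_tW_i|\le C,\qquad\rho\sum_{l\ge1}|K_{il}|^2\le C,\qquad|K_{ij}|=O(\Lambda). \tag{5}$$

**Step 2: one update.** Let $t<N'$ be good and let $k=\pi(t+1)$. Given the past, $k$ is uniform on $U_t$, which has at least $N/\kappa$ elements, and $\Gamma_k$ has its original law.

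Put $E_k=K_{kk}-g_k$, so that $\|E_k\|\le\Lambda_t$. Then
$$I-K_{kk}\Gamma_k=(I-E_kT_k)(I-g_k\Gamma_k). \tag{6}$$
This matrix is invertible. Woodbury's identity shows that $H_{t+1}$ is invertible and that
$$G_{t+1}-G_t=G_tW_k\widehat T_kW_k^*G_t,\qquad\widehat T_k=T_k(I-E_kT_k)^{-1}. \tag{7}$$
The matrix $\widehat T_k$ is Hermitian, and $\|\widehat T_k-T_k\|\le2\Lambda_t\|T_k\|^2$. Averaging over $\Gamma_k$ alone, (H3) gives
$$\|\widehat T_k\|\le C,\qquad\mathbb E\|\widehat T_k\|^2\le C\rho,\qquad\|\mathbb E\widehat T_k\|\le C\rho\Lambda_t. \tag{8}$$

Let $\tau$ be the first time that is not good. In Steps 3–5 we fix $\theta$ and the indices involved. We set the increment $X_s$ to zero unless $s<\tau$, $\theta\in\Theta_{e(s)}$, and those indices lie in $U_{s+1}^+$. In particular, the nonzero increments have $k=\pi(s+1)$ different from those indices.

We apply (3) a total of $O(N^3)$ times, so all applications hold together with probability at least $1-N^{-10}$. On that event we show that every $t\le\min(\tau,N')$ is good. This forces $\tau>N'$.

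**Step 3: condition (G1).** Let $e=e(t)\ge1$, $\theta\in\Theta_e$ and $t_0=\lfloor(e-1)N/J\rfloor$. Time $t_0$ is good and $e(t_0)\le e-1$. So (4) gives $\|G_{t_0}(\theta)\|\le2\kappa J$.

By (5), (7), (8) and (H1), the increments $X_s=G_{s+1}-G_s$ satisfy
$$\|X_s\|\le C,\qquad\|\mathbb E_sX_s\|=O(\Lambda L^2/N),$$
$$\mathbb E_sX_s^2\preceq\frac{C\rho}N\sum_kG_sW_kW_k^*G_s\preceq\frac{CL^2}NI.$$
The epoch has at most $N/J+1$ steps. By (3) and (2),
$$\|G_t\|\le2\kappa J+O\big(\Lambda L^2/J+L\sqrt{\omega/J}+\omega\big)=o(L).$$

**Step 4: condition (G2).** The increment of $K_{ij}$ is $X_s=K_{ik}\widehat T_kK_{kj}$, with $k\ne i,j$. Thus $|X_s|=O(\Lambda^2)$. By Cauchy–Schwarz, (5), (8) and (G3), with sums over $k\in U_s\setminus\{i,j\}$,
$$|\mathbb E_sX_s|\le\frac{C\Lambda_s}N\,\rho\sum_k|K_{ik}||K_{kj}|\le\frac{C\Lambda_s}N,$$
$$\mathbb E_s|X_s|^2\le\frac CN\,\rho\sum_k|K_{ik}|^2|K_{kj}|^2\le\frac{C\phi_s}N.$$
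Since $\sum_{s<t}\Lambda_s/N\le\Lambda_t/A$, at time $t$ we get
$$|K_{ij}-W_i^*MW_j|\le(C/A)\Lambda_t+O(\epsilon\sqrt\omega+\Lambda^2\omega)<\Lambda_t.$$

**Step 5: condition (G3).** Fix $i$. At time $s$ write $V=U_s\setminus\{i\}$ and $a_j=K_{ij}$. The update removes the term $j=k$ from $F_s(i)$. It changes each other $a_j$ by $b_j=a_k\widehat T_kK_{kj}$. We use the inequality
$$|a+b|^4\le|a|^4+4|a|^2\operatorname{Re}\operatorname{tr}(ba^*)+8|a|^2|b|^2+3|b|^4.$$
Together with (G3) for $i$ and for $k$, it gives $F_{s+1}(i)-F_s(i)\le X_s:=X_s'+X_s''$, where
$$X_s'=4\operatorname{Re}\operatorname{tr}(a_k\widehat T_ky_k),\qquad X_s''=C|a_k|^2\|\widehat T_k\|^2\phi_s,\qquad y_k=\rho\sum_{j\in V\setminus\{k\}}|a_j|^2K_{kj}a_j^*.$$
By (5) and (8),
$$0\le X_s''=O(\Lambda^2\epsilon^2),\qquad\mathbb E_sX_s''\le C\phi_s/N,\qquad\mathbb E_s(X_s'')^2=O(\Lambda^2\epsilon^4/N).$$

We need two bounds on $y_k$. First, Hölder's inequality gives
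$$|y_k|\le F_s(k)^{1/4}F_s(i)^{3/4}\le\phi_s.$$
Second, put $z=\rho\sum_{j\in V}|a_j|^2W_ja_j^*$. By (H1),
$$|z|^2\le\kappa\rho\sum_{j\in V}|a_j|^6=O(\Lambda^2\epsilon^2).$$
Since $y_k=W_k^*G_sz-\rho|a_k|^2K_{kk}a_k^*$, conditions (H1) and (G1) give
$$\rho\sum_{k\in V}|y_k|^2=O(L^2\Lambda^2\epsilon^2).$$
Consequently $|X_s'|=O(\Lambda\epsilon^2)$, and
$$|\mathbb E_sX_s'|\le\frac{C\Lambda_s}N\,\rho\sum_{k\in V}|a_k||y_k|=O\Big(\frac{L\Lambda^2\epsilon}N\Big)=o\Big(\frac{\epsilon^2}N\Big),$$
$$\mathbb E_s(X_s')^2\le\frac{C\phi_s}N\,\rho\sum_{k\in V}|a_k|^2|y_k|\le\frac{C\phi_s^{3/2}}N\Big(\rho\sum_{k\in V}|y_k|^2\Big)^{1/2}=O\Big(\frac{L\Lambda\epsilon^4}N\Big).$$
By (3) and (2),
$$F_t(i)\le C\epsilon^2+(C/A)\phi_t+o(\epsilon^2)+O\big(\epsilon^2(\sqrt{L\Lambda\omega}+\Lambda\omega)\big)<\phi_t.$$

**Conclusion.** All times up to $N'$ are good. Statement 1 is (4) with $\delta=1/2$, and statement 2 follows from (G2). By (6),
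$$\det H_{t+1}/\det H_t=\det(I-E_kT_k)\det(I-g_k\Gamma_k),$$
which gives statement 3. Finally, a rank-one update changes $\operatorname{neg}$ by at most one, in the direction $\operatorname{sgn}\Gamma_k$. It does so exactly when this ratio is negative, that is, when $g_k\Gamma_k>1$. This gives statement 4. ∎

## 3. Independent samples

Let $d\in\{1,2\}$. Let $x^1,\dots,x^d$ be jointly distributed incoherent vectors of dimensions $p_a$, with $p_a/n\to c_a\in(0,\infty)$. If $d=2$, assume that $\mathbb Ex^1(x^2)^*=R+o(1)$, where $R$ has bounded rank.

Let $W$ be the block-diagonal matrix with the $d$ columns $x^a/\sqrt{p_a}$, and let $W_1,W_2,\dots$ be independent copies. Fix a real invertible matrix $g=\operatorname{diag}(g_{aa})$ and a real symmetric $d\times d$ matrix $T$ such that $I+gT$ is invertible. Put
$$M=\operatorname{diag}(g_{aa}I_{p_a}),\qquad\Gamma=T(I+gT)^{-1},\qquad Y=WTW^*,$$
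$$H=M^{-1}+n\,\mathbb EY-\sum_{i\le n}W_i\Gamma W_i^*.$$

**Proposition 5.** Suppose that there are numbers $\chi_a>0$ with
$$g_{aa}^2\sum_bT_{ab}^2\chi_b<c_a\chi_a\quad\text{for every }a. \tag{9}$$
Then the following hold.

1. $\|H^{-1}\|\le C$ whp, for some constant $C$.
2. $u^*(H^{-1}-M)v\to0$ for any deterministic unit vectors $u,v$.
3. $n^{-1}\log|\det H|$ converges to a constant that depends only on $(c_a)$, $g$ and $T$.
4. If $d=1$ and $\Gamma>0$, then whp $\operatorname{neg}H=\operatorname{neg}M+n\mathbf 1\{1+gT<0\}$.

By statement 1, all four statements survive an $o(1)$ Hermitian perturbation of $H$.

**Proof.** We realize the sample as a sparse random subset of a slightly larger population and apply Theorem 4. Let $N=\lceil n\log^2n\rceil$ and $\ell=\log N$.

**Truncation.** By (I1), there is a sequence $\eta_n\to0$ such that the event
$$\mathcal E=\{\,||x^a|^2/p_a-1|\le\eta_n\text{ for all }a\}$$
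satisfies $\mathbb P(\mathcal E^c)=o(1/n)$ and $\sum_a\mathbb E|x^a|^2\mathbf 1_{\mathcal E^c}=o(1)$. Conditioning on $\mathcal E$ changes the law of the $n$ samples by $o(1)$ in total variation. It changes the second-moment matrices by $o(1)$, and it preserves (I2). We may therefore assume that $W^*W=I+o(1)$ surely.

**Fixed directions.** We claim that for every deterministic unit vector $u$,
$$\mathbb P\big(|W^*u|>C\ell^{-7/2}\big)\le Cn^{-1}\ell^{-5/2}=o(1/N). \tag{10}$$
It suffices to treat one column $w$ of $W$. By (I2), we have $\mathbb P(|\langle w,w'\rangle|>\epsilon_0)\le\delta$, with $\epsilon_0=C\ell^{-7}$ and $\delta=Cn^{-2}\ell^{-12}$.

Let $\mathcal B=\{|u^*w|^2>2\epsilon_0\}$, and assume $\mathbb P(\mathcal B)>0$. Let $\tilde w$ be $w$ conditioned on $\mathcal B$ and multiplied by the phase that makes $u^*\tilde w>0$. With $\tilde w'$ an independent copy,
$$2\epsilon_0\le|\mathbb E\tilde w|^2=\mathbb E\langle\tilde w,\tilde w'\rangle\le\epsilon_0+2\delta/\mathbb P(\mathcal B)^2.$$
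Thus $\mathbb P(\mathcal B)\le\sqrt{2\delta/\epsilon_0}$, which proves (10).

**A monotone direction.** Let $\Pi$ be the orthogonal projection onto $\operatorname{ran}R\oplus\operatorname{ran}R^*$, with $\Pi=0$ if $d=1$. It has bounded rank and commutes with $M$. Put
$$\chi=\operatorname{diag}(\chi_a),\qquad X=\operatorname{diag}(\chi_aI_{p_a})+C_1\Pi.$$
By (10), $W^*XW=\chi+o(1)$ outside an event of probability $o(1/n)$. Hence
$$n\,\mathbb E[YXY]=n\,\mathbb E[WT\chi TW^*]+o(1).$$
The diagonal blocks of the right side are $c_a^{-1}\sum_bT_{ab}^2\chi_b\,I+o(1)$. Its off-diagonal part is at most $C\Pi+o(1)$, with $C$ independent of $C_1$. Taking $C_1$ large and using (9), we find $c_0>0$ such that, for large $n$,
$$M^{-1}XM^{-1}-n\,\mathbb E[YXY]\succeq c_0I. \tag{11}$$
Set $M(\theta)=M-\theta\theta_0X$, where $\theta_0>0$ is a small constant.

**The population.** Draw $W_1,\dots,W_N$ independently, and put $W_0=[u,v]$. By (I2), (10) and a union bound, (H2) holds whp for all $\theta$ simultaneously.

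Suppose that $Z=WBW^*$, where $B=B(W)$ is Hermitian and bounded. Then $\|Z\|\le C$ and $\|\mathbb EZ^2\|\le C/n$. For $N_1\asymp N$ independent copies, (3) gives whp
$$\frac n{N_1}\sum_{i\le N_1}Z_i=n\,\mathbb EZ+O\big(\sqrt{n\omega/N}\big)=n\,\mathbb EZ+o(1). \tag{12}$$
Call the population *regular* if (H2) holds and (12) holds with $N_1=N$ for $Z=WW^*$ and for $Z=YXY$. It is regular whp.

**The updates.** Fix a regular population and a small constant $\eta>0$. Let $N'=\lfloor(1-\eta)N\rfloor$ and $\rho=n/N'$. Then (H1) holds.

Write $g_i(\theta)=W_i^*M(\theta)W_i$, and define
$$T_i^1=\Gamma(I-g_i\Gamma)^{-1},\qquad T_i^0=-\frac\rho{1-\rho}T_i^1,\qquad\Gamma_i^0=T_i^0(I+g_iT_i^0)^{-1}.$$
These are well defined, since $g_i=g+O(\theta_0)+o(1)$ and $I-g\Gamma=(I+gT)^{-1}$. Moreover $T_i^1=T+O(\theta_0)+o(1)$.

Let $\xi_i$ be independent Bernoulli$(\rho)$ variables. Take $\Gamma_i=\Gamma$ if $\xi_i=1$, and $\Gamma_i=\Gamma_i^0$ otherwise. Then $T_i=T_i^{\xi_i}$, so (H3) holds.

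To check (H4), note that
$$\partial_\theta T_i^1=-\theta_0T_i^1W_i^*XW_iT_i^1,\qquad\partial_\theta\Gamma_i^0=-\rho\,\partial_\theta T_i^1+O(\rho^2).$$
Therefore, uniformly in $t$, $\pi$ and $\xi$,
$$\theta_0^{-1}\partial_\theta H_t=M^{-1}XM^{-1}-\rho\sum_{s\le t:\ \xi_{\pi(s)}=0}Y_{\pi(s)}XY_{\pi(s)}+O(\theta_0)+o(1).$$
The summands are positive semidefinite, and
$$\rho\sum_{i\le N}Y_iXY_i=(1-\eta)^{-1}n\,\mathbb E[YXY]+o(1).$$
So (11) gives (H4) when $\eta$ and $\theta_0$ are small. Theorem 4 now applies with a fixed $\kappa$.

**Recovering the sample.** Condition on the event that exactly $n$ of $\xi_{\pi(1)},\dots,\xi_{\pi(N')}$ equal $1$. This event is independent of the population. It has probability at least $1/(N+1)$, because $n$ is the mode of the binomial law. The conclusions of Theorem 4 therefore still hold whp.

Given $\pi$ and $\xi$, the $n$ selected $W_i$ form an i.i.d. sample, and so do the $N'-n$ unselected ones. At $\theta=0$ we have $g_i=g+o(1)$ and $\Gamma_i^0=-\rho(T+o(1))$. By (12), the unselected terms contribute $n\mathbb EY+o(1)$. Hence $H_{N'}(0)=H+o(1)$.

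Statements 1, 2 and 4 follow from Theorem 4. For statement 3, note that $\sum\|T_i\|=O(n)$ and that
$$\log|\det(I-g_i\Gamma_i^0)|=\rho\,(\operatorname{tr}(gT)+o(1)).$$
The limit is therefore $-\sum_ac_a\log|g_{aa}|-\log|\det(I+gT)|+\operatorname{tr}(gT)$. ∎

We will use a standard fact about probability measures on a fixed interval $[0,b]$. Weak convergence follows from convergence of the logarithmic potentials $\int\log(z-t)\,d\mu(t)$ for all large $z$. This holds by compactness, since the potential determines the moments.

## 4. Proof of Theorem 2

Take $d=1$ and a real $\zeta$ with $0<|\zeta|<1$ and $1+\sqrt c\,\zeta\ne0$. Put
$$T=c(1+\sqrt c\,\zeta),\qquad g=\sqrt c\,\zeta/T.$$
Then $\Gamma=c$, and (9) reduces to $\zeta^2<1$. Moreover
$$H=(z+o(1))I-\frac{cn}pS_{xx},\qquad z=1+c+\sqrt c\,(\zeta+\zeta^{-1}).$$
Statement 4 of Proposition 5 gives, whp:

- $\operatorname{neg}H=0$ if $\zeta>0$;
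- $\operatorname{neg}H=p$ if $\zeta<0$ and $c\le1$;
- $\operatorname{neg}H=n$ if $c>1$ and $\zeta<-1/\sqrt c$.

Letting $\zeta\to\pm1$ shows that the top $\min(p,n)$ eigenvalues of $S_{xx}$ lie within $o(1)$ of $[(1-\sqrt c)^2,(1+\sqrt c)^2]$.

By statement 3, the logarithmic potential at large $z$ has the same limit as for Gaussian $x$. The spectral law therefore converges to the Marchenko–Pastur law. This also gives the reverse inequalities at both edges. ∎

## 5. Proof of Theorem 1

By Theorem 2, whp the matrices $S_{xx}^{\pm1}$ and $S_{yy}^{\pm1}$ are bounded, and hence so is $S_{xy}$. By statement 3 of Proposition 5, applied as in Section 4 with $z=0$, the limits of $n^{-1}\log\det S_{xx}$ and $n^{-1}\log\det S_{yy}$ exist and depend only on $c_1,c_2$.

**Linearization.** Put $a=c_1(1-c_2)$, $b=c_2(1-c_1)$ and $\zeta_*=\sqrt{ab}$, and define
$$\lambda(\zeta)=(a+\zeta)(1+b/\zeta),\qquad\Delta(\zeta)=(1-c_1)(1-c_2)-\zeta.$$
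The function $\lambda$ maps the punctured disc $0<|\zeta|<\zeta_*$ conformally onto $\mathbb C\setminus[d_-,d_+]$. By (1), neither $a+\zeta$ nor $\Delta$ vanishes on this disc.

For $i\le k$ let $\zeta_i=c_1c_2/r_i$. Then $\lambda(\zeta_i)=\gamma(r_i)$, and $\zeta_i<\zeta_*$ exactly when $r_i>r_c$.

For real $\zeta$ in the punctured disc, apply Proposition 5 with
$$g=\begin{pmatrix}1&0\\0&\zeta\end{pmatrix},\qquad T=\begin{pmatrix}-c_1&1\\1&-c_2/\zeta\end{pmatrix},\qquad\Gamma=-\frac1\Delta\begin{pmatrix}a+\zeta&-1\\-1&1+b/\zeta\end{pmatrix}.$$
Condition (9) reads
$$\frac{\zeta^2}{c_2(1-c_2)}<\frac{\chi_2}{\chi_1}<c_1(1-c_1),$$
and it can be satisfied because $\zeta^2<ab$.

The diagonal blocks of $M^{-1}+n\mathbb EY$ are $o(1)$. So, up to $o(1)$, the matrix in the proposition is $H(\zeta):=\mathcal L(\zeta)+\mathcal R$, where
$$\mathcal L(\zeta)=\frac1\Delta\begin{pmatrix}(a+\zeta)\frac npS_{xx}&-\frac n{\sqrt{pq}}S_{xy}\\[2pt]-\frac n{\sqrt{pq}}S_{yx}&(1+b/\zeta)\frac nqS_{yy}\end{pmatrix},\qquad\mathcal R=\sum_{i\le k}\zeta_i^{-1/2}\begin{pmatrix}0&u_iv_i^*\\v_iu_i^*&0\end{pmatrix}.$$
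Taking a Schur complement gives
$$\det\mathcal L(\zeta)=\frac{(n/p)^p(n/q)^q(a+\zeta)^{p-q}}{\Delta^{p+q}}\det S_{xx}\det S_{yy}\prod_{j\le q}(\lambda(\zeta)-\lambda_j). \tag{13}$$
As in [4, 2], we reduce to a determinant of fixed size. Since $\mathcal R$ has rank $2k$, statement 2 of Proposition 5 gives
$$f_n(\zeta):=\frac{\det\mathcal L(\zeta)}{\det H(\zeta)}=\det\big(I-H(\zeta)^{-1}\mathcal R\big)\to\prod_{i\le k}(1-\zeta/\zeta_i). \tag{14}$$

**The spectral law.** For $0<\zeta<c_1c_2$, we have $\lambda(\zeta)>1$ and the limit in (14) is nonzero. By (13) and statement 3, the quantity $q^{-1}\sum_j\log(\lambda(\zeta)-\lambda_j)$ has a limit that depends only on $c_1,c_2,\zeta$. This limit is thus the same as for independent Gaussian vectors. Wachter's theorem now gives convergence of the empirical law.

**Outliers.** Let $Z$ be a compact interval in $(-\zeta_*,\zeta_*)\setminus\{0\}$. Whp, $H(\zeta)$ is analytic with bounded derivative in a complex neighbourhood of $Z$. By statement 1, each point of $Z$ is the center of a fixed disc on which $\|H^{-1}\|$ is bounded whp. Finitely many such discs cover $Z$, and $f_n$ is analytic and bounded on their union.

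Vitali's theorem, applied along almost surely convergent subsequences, shows that (14) holds locally uniformly there. By Hurwitz's theorem, the zeros of $f_n$ near $Z$ converge, with multiplicity, to the $\zeta_i$ lying there. By (13), these zeros are the preimages under $\lambda$ of the $\lambda_j$.

Hence, for every small $\delta>0$, whp the number of $\lambda_j$ outside $[d_--\delta,d_++\delta]$ equals $\#\{i:r_i>r_c\}$. These eigenvalues converge to the corresponding $\gamma(r_i)$. Since Wachter's law charges every neighbourhood of $d_\pm$, this proves (a) and (b).

**Eigenvectors.** Fix $i\le k$ and $0<\zeta<c_1c_2$. Put $\lambda_j=0$ for $j>q$. The upper left block of $\mathcal L^{-1}$ is
$$\frac pn\,\Delta\,(1+b/\zeta)\sum_{j\le p}\frac{\hat u_j\hat u_j^*}{\lambda(\zeta)-\lambda_j}.$$
On the other hand, $\mathcal L^{-1}=(I-H^{-1}\mathcal R)^{-1}H^{-1}$. By statement 2, the quadratic form of this block at $u_i$ tends to $(1-\zeta/\zeta_i)^{-1}$.

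The measures $\sum_j\langle\hat u_j,u_i\rangle^2\delta_{\lambda_j}$ have total mass $u_i^*S_{xx}^{-1}u_i$, which is bounded whp. They therefore converge weakly to the measure $\nu$ with
$$\int\frac{d\nu(t)}{\lambda(\zeta)-t}=\frac{\zeta}{c_1\Delta(\zeta)(b+\zeta)(1-\zeta/\zeta_i)}.$$
This identity extends analytically to all nonreal $\zeta$ in the disc.

If $\zeta_i<\zeta_*$, taking the residue gives
$$\nu(\{\gamma(r_i)\})=\frac{ab-\zeta_i^2}{c_1\Delta(\zeta_i)(b+\zeta_i)}=\frac{r_i^2-r_c^2}{(r_i-r_c^2)\big((1-c_1)r_i+c_1\big)}.$$
When $r_i$ is simple, $\lambda_i$ is the only eigenvalue near $\gamma(r_i)$. So this is the limit of $\langle\hat u_i,u_i\rangle^2$.

The transform has at most a simple pole at $\zeta_*$, whereas $\lambda(\zeta)-d_+=(\zeta-\zeta_*)^2/\zeta$. Thus $\nu(\{d_+\})=0$. If $r_i\le r_c$, then $\lambda_i\to d_+$, and so $\langle\hat u_i,u_i\rangle\to0$. This proves (c).

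**Centering.** If $x$ and $y$ have mean zero, then $(1,x)$ and $(1,y)$ are isotropic and incoherent. They have one additional population correlation, equal to $1$. Their sample canonical correlations are $1$ together with those of the empirically centered data. Apply (a) and (b) to this pair. ∎

## 6. Proof of Theorem 3

Let $p=\operatorname{rank}P=(\alpha+o(1))N$. Write $P_{ij}=f_i^*f_j$, where $f_i\in\mathbb C^p$ and $\sum f_if_i^*=I$. The nonzero eigenvalues of $P_{S,S}$ are those of $Q_S=\sum_{i\in S}f_if_i^*$. Put $W_i=\sqrt\alpha\,f_i/|f_i|$. Then $\sum_{i\in S}W_iW_i^*=Q_S+o(1)$, uniformly in $S$.

First assume $\alpha+\beta<1$. Let $u_*=\sqrt{\alpha/((1-\alpha)\beta(1-\beta))}$, so that $\beta u_*<1$. For $0<u<u_*$, define
$$\sigma=(1+(1-\beta)u)(1-\beta u),\qquad w=\beta(1+(1-\beta)u)\in(0,1),$$
$$z(u)=\frac{\alpha\sigma}u+w=\alpha+\beta-2\alpha\beta+\frac\alpha u+(1-\alpha)\beta(1-\beta)u.$$
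On $(0,u_*)$ we have $z'<0$, and $z(u_*)=d_+(\alpha,\beta)$.

In Theorem 4 take
$$\rho=1,\qquad W_0=0,\qquad M=\frac u{\alpha\sigma}I,\qquad\Gamma_i=\xi_i-w,$$
where the $\xi_i$ are independent Bernoulli$(\beta)$ variables. Then $g_i=u/\sigma$, and direct calculation gives
$$1-g_i\Gamma_i=\frac1{1+(\xi_i-\beta)u}>0,\qquad T_i=(\xi_i-\beta)\sigma.$$
Also
$$-\partial_uH_t=-z'(u)I+\beta(1-\beta)\Big(I-\sum_{s\le t}W_{\pi(s)}W_{\pi(s)}^*\Big)\succeq(-z'(u)-o(1))I.$$
So (H1)–(H4) hold if $u$ is replaced by $u-\theta\theta_0$ with $\theta_0$ small.

Let $N'=\lfloor(1-\eta)N\rfloor$ and $S'=\{\pi(s):s\le N',\ \xi_{\pi(s)}=1\}$. Given its size, $S'$ is uniform, and $|S'|/N\to(1-\eta)\beta$. We have
$$H=z(u)I-Q_{S'}-wQ_{U_{N'}}+o(1). \tag{15}$$

**Upper bound.** Statement 4 gives $H\succ0$, and hence $\|Q_{S'}\|\le z(u)+o(1)$. Apply this with a slightly larger density $\beta'$ in place of $\beta$, and choose $\eta$ so that $(1-\eta)\beta'>\beta$. We can then couple the sets so that $S\subset S'$ whp. Letting $u\uparrow u_*$ and $\beta'\downarrow\beta$ gives $\|Q_S\|\le d_+(\alpha,\beta)+o(1)$.

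**Lower bound.** Use the density $\beta$ itself, with $z(u)>2$, and couple the sets so that $S'\subset S$ whp. By (15), $H$ differs from $z(u)I-Q_S$ by a matrix of rank $O(\eta N)$ plus $o(1)$. Both matrices have spectrum in $[1/2,z(u)+1]$. By interlacing, their log-determinants differ by $O(\eta N)+o(N)$.

Statement 3 and the law of large numbers, followed by $\eta\to0$, give
$$\frac1N\log\det(z(u)I-Q_S)\to\alpha\log\frac{\alpha\sigma}u-\beta\log(1+(1-\beta)u)-(1-\beta)\log(1-\beta u).$$
This limit does not depend on $P$. A uniformly random projection satisfies our hypotheses whp, and for it the nonzero spectrum follows Wachter's law [22]. The limiting spectral law of $Q_S$ therefore has right endpoint $d_+(\alpha,\beta)$. Hence $\|Q_S\|\to d_+(\alpha,\beta)$.

**Remaining cases.** If $\alpha+\beta\ge1$, then $\|Q_S\|\to1$, by monotonicity in $S$ and because $d_+(\alpha,1-\alpha)=1$.

For the lower edge, the eigenvalue in question equals $1-\|Q_{S^c}\|$ when $p\le|S|$. It equals $1-\|(I-P)_{S,S}\|$ when $|S|\le p$. The projection $I-P$ satisfies the hypotheses with $1-\alpha$ in place of $\alpha$, and
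$$1-d_+(\alpha,1-\beta)=1-d_+(1-\alpha,\beta)=d_-(\alpha,\beta).$$
This completes the proof. ∎

## 7. Examples and sharpness

**Independent coordinates.** Let the coordinates of $x$ be i.i.d. copies of a fixed real variable $\xi$ with mean $0$, variance $1$ and finite fourth moment. For centered i.i.d. variables $Z_i$, the Fuk–Nagaev inequality [16] gives
$$\mathbb P\Big(\Big|\sum_{i\le p}Z_i\Big|>t\Big)\le p\,\mathbb P(|Z|>t/3)+C\big(p\,\mathbb EZ^2/t^2\big)^3.$$
Taking $Z=\xi^2-1$ and integrating over $t\ge\eta p$ gives (I1). Taking $Z=\xi\xi'$ bounds the probability in (I2) by $p^{-3+o(1)}$.

**Concentrated quadratic forms.** The papers [8, 13] assume polynomial moment bounds on $|x|$. They also assume, for all $\varepsilon,D>0$ and uniformly in $A$, that
$$\mathbb P\big(|x^*Ax-\operatorname{tr}A|>p^\varepsilon|A|\big)=O(p^{-D})$$
in the isotropic case. This class includes centered isotropic log-concave vectors. The choices $A=I$ and $A=x'x'^*$ give (I1) and (I2).

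**Product states.** Let $x=\sqrt p\,\varphi_1\otimes\dots\otimes\varphi_t$, where the $\varphi_i$ are independent uniform unit vectors in $\mathbb R^D$ or $\mathbb C^D$. Here $D\ge2$, and $p=D^t\to\infty$ in any manner. Then $x$ is isotropic and $|x|^2=p$.

For a sufficiently large absolute constant $j$, we have $\mathbb E|\langle\varphi,\varphi'\rangle|^{2j}\le D^{-3}$ for all $D\ge2$. Indeed, for $j\ge4$ this moment is at most $105D^{-4}$, and for each fixed $D$ it tends to zero as $j\to\infty$. Hence $\mathbb E|\langle x,x'\rangle/p|^{2j}\le p^{-3}$, and Markov's inequality gives (I2).

For fixed $D$ and non-scalar Hermitian $A$, the form $x^*(A\otimes I)x/p=\varphi_1^*A\varphi_1$ does not concentrate.

**Proposition 6.** Theorem 1 fails if $\log^7p$ in (I2) is replaced by $\log p$, even when $x$ and $y$ are independent.

**Proof.** Let $p=q$ and $p/n\to c\in(0,1/2)$, and put $s=\lfloor(c/20)\log p\rfloor$. Let $x$ have $s$ nonzero entries $\pm\sqrt{p/s}$, with uniformly random positions and signs. Let $y$ be an independent copy.

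Then $x$ is isotropic and $|x|^2=p$. Two independent supports share at least three points with probability at most $s^6/p^3$. So
$$\mathbb P\big(|\langle x,x'\rangle|>2p/s\big)\le p^{-3+o(1)},$$
and the weakened hypothesis holds.

Call an index $i$ *exposed* if some coordinate is nonzero in $x_i$ and zero in all the other $x_j$. Each index is exposed with probability at least $(1-s/p)^{n-1}\ge n^{-0.1}$. Changing one observation changes the number of exposed indices by at most $2s+1$. By the bounded differences inequality, whp at least $n^{0.8}$ indices are exposed.

The exposed sets for $x$ and for $y$ are independent and exchangeable, so whp they share an index $i$. The $i$-th coordinate vector of $\mathbb R^n$ then lies in the row spaces of both data matrices. Sample canonical correlations are the cosines of the principal angles between these row spaces, which is also their definition when $S_{xx}$ or $S_{yy}$ is singular. Hence $\lambda_1=1>d_+$ whp. ∎
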